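\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pw}{\mathrm P^\omega}
\newcommand{\Ew}{\mathrm E^\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
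\newcommand{\cM}{\mathcal M}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[A criterion for lower Gaussian bounds in the RCM]{A necessary and sufficient condition for lower Gaussian heat kernel bounds in the ergodic Random Conductance Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random walks among ergodic conductances on $\Z^d$, which may be unbounded and may vanish. If the conductances have finite mean and the effective conductivity is positive definite, we prove a Gaussian lower bound on the heat kernel, with asymptotically optimal constants and at all distances, for times beyond stationary thresholds attached to the two endpoints. Neither mixing nor negative moments are assumed. For the constant speed walk both hypotheses are also necessary. Under moment conditions one of the two thresholds can be dropped. Lower bounds on the Green's function follow.
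\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Model}
Let $d\ge2$, let $E_d$ be the set of nearest-neighbour edges of $\Z^d$, and let $e_1,\dots,e_d$ be the unit vectors. We write $|x|:=\max_i|x_i|$ and $B(x,n):=\{y\in\Z^d:|y-x|\le n\}$. An environment is an element $\om$ of $\Omega:=[0,\infty)^{E_d}$. The conductance of an edge $\{x,y\}$ is denoted by $\om(x,y)$, and $\om(x,y):=0$ for all other pairs. Put
\[
\mu(x):=\sum_y\om(x,y),\qquad \cC:=\{x\in\Z^d:\mu(x)>0\}.
\]
The shifts act by $(\tau_z\om)(x,y):=\om(x+z,y+z)$. Let $\PP$ be a probability measure on $\Omega$, with expectation $\EE$. The following is in force throughout.

\begin{assumption}\label{ass:erg}
$\PP$ is stationary and ergodic under the shifts. Almost surely, $\cC$ is non-empty and any two of its points are joined by a path of edges with positive conductance.
\end{assumption}

The second part is automatic for positive conductances. It also covers percolation models with a unique infinite cluster, after the finite clusters have been deleted. We regard every random variable $F$ on $\Omega$ as the stationary field $F(x):=F(\tau_x\om)$, and every event $G$ as the random set $\{x:\tau_x\om\in G\}$.

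A \emph{speed measure} is a finite random variable $\theta\geq0$ with $\{x:\theta(x)>0\}=\cC$. Let $X$ be the minimal Markov chain on $\cC$ with generator
\[
\cL f(x):=\frac1{\theta(x)}\sum_y\om(x,y)\big(f(y)-f(x)\big).
\]
The choice $\theta=\mu$ gives the \emph{constant speed random walk} (CSRW), and $\theta=\one_\cC$ gives the \emph{variable speed random walk} (VSRW). We write $\Pw_x$ and $\Ew_x$ for the law and expectation of $X$ started at $x$. The heat kernel is the symmetric function
\[
p^\om(t,x,y):=\Pw_x[X_t=y]/\theta(y),\qquad x,y\in\cC.
\]

\subsection{Main Results}
Gaussian lower bounds on $p^\om$ are known for uniformly elliptic conductances \cite{De99}, for supercritical percolation clusters \cite{Ba04,Sa17}, and for the VSRW among i.i.d.\ conductances bounded from below \cite{BD10}. For positive ergodic conductances with $\om(e)\in L^p(\PP)$, $\om(e)^{-1}\in L^q(\PP)$ and $1/p+1/q<2/d$, the CSRW satisfies Gaussian upper bounds \cite{ADS16a}, near-diagonal lower bounds and a local limit theorem \cite{ADS16}. For the VSRW, a quenched local limit theorem under moment conditions is proved in \cite{BS22}, and an annealed one for integrable conductances bounded from below in \cite{DKS}.

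Off the diagonal, the closest earlier result is due to Andres and Halberstam. See \cite{Ta21} for a version for diffusions and \cite{An25} for a recent survey.

\begin{theorem}[{\cite[Theorem 1.4]{AH}}]\label{thm:AH}
Consider the CSRW among positive conductances which satisfy the FKG inequality with polynomial mixing, a spectral gap inequality, finite range dependence, or negative association, as specified in \cite[Assumption 1.3]{AH}. If $\om(e)$ and $\om(e)^{-1}$ have sufficiently many moments, there are $c,C\in(0,\infty)$ and a random variable $N$ with a polynomial tail bound such that, almost surely,
\begin{equation}\label{eq:gauss}
p^\om(t,x,y)\ge c\,t^{-d/2}\exp\big(-C|x-y|^2/t\big)
\end{equation}
whenever $t\ge N(x)(1\vee|x-y|)$.
\end{theorem}

It was left open in \cite{AH} whether moment conditions alone suffice. We will see that the lower bound is governed by the effective conductivity, rather than by mixing or negative moments. Let $\bar\mu:=\EE[\mu(0)]$ and $\bar\theta:=\EE[\theta]$. If $\bar\mu<\infty$, the \emph{effective conductivity} is the symmetric matrix $A$ given by
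\begin{equation}\label{eq:A}
\xi\cdot A\xi:=\inf_{\phi\in L^\infty(\PP)}\ \sum_{i=1}^d\EE\Big[\om(0,e_i)\big(\xi_i+\phi(e_i)-\phi(0)\big)^2\Big],\qquad\xi\in\R^d.
\end{equation}

\begin{assumption}\label{ass:A}
$\bar\mu<\infty$, $\bar\theta<\infty$, and $A$ is positive definite.
\end{assumption}

Under this assumption, the homogenized heat kernel $k_t$ is defined by
\[
\Sigma:=\frac{2A}{\bar\theta},\qquad \sigma(x):=\frac12\,x\cdot\Sigma^{-1}x,\qquad
k_t(x):=\frac{e^{-\sigma(x)/t}}{\bar\theta\sqrt{(2\pi t)^d\det\Sigma}}.
\]
Constants $c,c_i\in(0,\infty)$ are deterministic. They depend only on $d$, $\PP$ and $\theta$ unless indicated otherwise, and $c$ may change from line to line. The next two theorems are our main results.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{ass:erg} and \ref{ass:A} hold.
\begin{enumerate}
\item[(i)] For every $\eps\in(0,1)$ there is a finite random variable $N_\eps$ such that, almost surely, for all $x,y\in\cC$ and $t\ge N_\eps(x)\vee N_\eps(y)$,
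\begin{equation}\label{eq:sharp}
p^\om(t,x,y)\ge(1-\eps)\,k_t(0)\exp\big(-(1+\eps)\,\sigma(x-y)/t\big).
\end{equation}
\item[(ii)] There are $c_1,c_2$ and a finite random variable $N$ such that, almost surely, for all $x,y\in\cC$ and $t\ge N(x)\vee N(y)$,
\begin{equation}\label{eq:crude}
p^\om(t,x,y)\ge c_1t^{-d/2}\exp\big(-c_2|x-y|\log(1+|x-y|/t)\big).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:iff}
Suppose that Assumption \ref{ass:erg} holds. For the CSRW the following are equivalent.
\begin{enumerate}
\item[(a)] Assumption \ref{ass:A} holds.
\item[(b)] There are $c,C\in(0,\infty)$ and a finite random variable $N$ such that, almost surely, \eqref{eq:gauss} holds for all $x,y\in\cC$ and $t\ge N(x)\vee N(y)$.
\item[(c)] Statement \textup{(b)} holds when restricted to $|x-y|\le\sqrt t$.
\end{enumerate}
If $\bar\mu<\infty$, the same equivalence holds for every speed measure.
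\end{theorem}

\begin{remark}\label{rem:main}
(i) The conclusion of Theorem \ref{thm:AH} implies (c), with $N$ replaced by $1\vee N^2$. So Assumption \ref{ass:A} is necessary for that conclusion as well.

(ii) By Proposition \ref{prop:llt} below, in \eqref{eq:sharp} one cannot replace $1-\eps$ by a number larger than $1$, nor $1+\eps$ by a number smaller than $1$. For $|x-y|\ge t$, the bound \eqref{eq:crude} has the same form as the upper bound for the CSRW in \cite{ADS16a}.

(iii) In this generality a threshold is needed at both endpoints, because of the traps studied in \cite{BBHK08}. Take i.i.d.\ conductances with $\PP[\om(e)\le s]=s^\alpha$ on $[0,1]$, where $\alpha(d+3)(4d-2)<d$. Assumption \ref{ass:A} holds for the CSRW by Example \ref{ex}. By the Borel--Cantelli lemma, for all large $n$ the set $B(0,n)\setminus\{0\}$ contains an edge $\{y,y'\}$ of conductance at least $1/2$ whose $4d-2$ adjacent edges have conductance at most $n^{-d-3}$. The CSRW leaves this edge at rate at most $cn^{-d-3}$, so $p^\om(n^2,0,y)\le cn^{-d-1}/\mu(0)$.
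\end{remark}

Moment conditions serve to exclude such traps. As a consequence of Theorem \ref{thm:main} we obtain a bound with a single threshold, as in Theorem \ref{thm:AH}.

\begin{theorem}\label{thm:one}
Suppose that Assumption \ref{ass:erg} holds, that the conductances are positive, and that $\om(e)\in L^p(\PP)$, $\om(e)^{-1}\in L^q(\PP)$ for all $e$ and $\theta\in L^r(\PP)$, where $p,q,r\in[1,\infty]$ satisfy
\begin{equation}\label{eq:pqr}
\frac1p+\frac1q<\frac2{d-1},\qquad\frac1q+\frac1r<\frac2d.
\end{equation}
Then $N_\eps$ can be chosen such that \eqref{eq:sharp} holds for all $x,y\in\Z^d$ and $t\ge N_\eps(x)$.
\end{theorem}

For the CSRW, \eqref{eq:pqr} reads $1/p+1/q<2/d$. For the VSRW it reads $q>d/2$ and $1/p+1/q<2/(d-1)$. These are the conditions of the local limit theorems in \cite{ADS16} and \cite{BS22}. We do not treat the case of equality in \eqref{eq:pqr}. We also prove no tail estimate for $N_\eps$, which comes from ergodic theorems; see Remark \ref{rem:tail} for an explicit threshold when the constants are not required to be optimal.

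For $d\ge3$ let $g^\om(x,y):=\int_0^\infty p^\om(t,x,y)\,dt$ and $\bar g(x):=\int_0^\infty k_t(x)\,dt$.

\begin{theorem}\label{thm:green}
Suppose that Assumptions \ref{ass:erg} and \ref{ass:A} hold, and let $\eps\in(0,1)$.
\begin{enumerate}
\item[(i)] If $d\ge3$, there is a finite random variable $N'_\eps$ such that, almost surely, $g^\om(x,y)\ge(1-\eps)\bar g(x-y)$ for all $x,y\in\cC$ with $|x-y|\ge N'_\eps(x)\vee N'_\eps(y)$.
\item[(ii)] Let the conductances be positive. There is $t_\eps<\infty$ such that
\[
\EE[p^\om(t,0,x)]\ge(1-\eps)k_t(0)e^{-(1+\eps)\sigma(x)/t}\qquad\text{for all }x\in\Z^d,\ t\ge t_\eps.
\]
If $d\ge3$, then also $\liminf_{|x|\to\infty}\EE[g^\om(0,x)]/\bar g(x)\ge1$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex}
Let $\bar\mu<\infty$ and consider the CSRW or the VSRW.

(i) By the Cauchy--Schwarz inequality, $\xi\cdot A\xi\ge\sum_i\xi_i^2/\EE[\om(0,e_i)^{-1}]$. So Theorem \ref{thm:main} applies, in every dimension, if $\om(e)^{-1}\in L^1(\PP)$ for all $e$.

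(ii) The matrix $A$ is monotone under stochastic domination: take a stationary monotone coupling and condition $\phi$ in \eqref{eq:A} on the smaller environment. It is positive definite for supercritical Bernoulli percolation (for instance by \cite{Ba04} and Theorem \ref{thm:iff}). If the conductances are positive and have finite range of dependence, then for small $\delta$ the edges with $\om(e)\ge\delta$ dominate such a percolation \cite{LSS97}. In this case a finite mean is therefore all that Theorem \ref{thm:main} requires.
\end{example}

\subsection{The Method}
The proof of Theorem \ref{thm:AH} chains a parabolic Harnack inequality along a row of balls, and uses mixing to control the Harnack constants. Under Assumption \ref{ass:A} the Harnack inequality may fail. We use instead that $A>0$ provides a stationary divergence-free flow of finite energy in every direction.

In Section \ref{sec:poincare} these flows are combined with a form of Allard's constancy lemma \cite{Al86} (see also \cite{DR16}) to give a Poincar\'e inequality in measure. It controls the medians of a function from one scale to the next, and leads to a pointwise inequality of Haj{\l}asz type \cite{Ha96}. In Section \ref{sec:near} we deduce the auxiliary limit theorems which give \eqref{eq:sharp} near the diagonal.

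Section \ref{sec:off} contains the proofs of Theorems \ref{thm:main} and \ref{thm:iff}. We first chain the medians of the logarithm of the Laplace transform of a hitting time. Only cubes centred at $x$ or $y$ occur in this chain, so the ergodic theorem suffices. The energy estimate comes from Moser's logarithmic test function \cite{Mo64}. To obtain the optimal constant we then transport a small power of a caloric function along the optimal flow. Related ideas appear in the work on Varadhan asymptotics between sets \cite{HR03}, and homogenized constants were obtained for periodic uniformly elliptic media in \cite{No97}.

In Section \ref{sec:one} we prove Theorem \ref{thm:one} by a De Giorgi iteration with the optimized cut-off functions of Bella and Sch\"affner \cite{BS21,BS22}. Theorem \ref{thm:green} is proved in Section \ref{sec:green}.

\section{Poincar\'e inequalities under a non-degenerate effective conductivity}\label{sec:poincare}

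Assumption \ref{ass:A} is in force from now on, except in the proof of Theorem \ref{thm:iff}. We write $\av f_{x,n}$ for the average of $f$ over $B(x,n)$, and
\begin{gather*}
\av f_n:=\av f_{0,n},\qquad S_Lf(x):=\av f_{x,L},\qquad \cM f(x):=\sup_{n\ge0}\av{|f|}_{x,n},\\
\osc_Lf(x):=\max_{B(x,L)}f-\min_{B(x,L)}f,\qquad\Gamma f(x):=\sum_y\om(x,y)(f(y)-f(x))^2.
\end{gather*}
Let $\cE(f):=\frac12\sum_x\Gamma f(x)$, $\om_i(x):=\om(x,x+e_i)$ and $\nabla_if(x):=f(x+e_i)-f(x)$. A vector field $V$ is viewed as a function on edges by $V(\{x,x+e_i\}):=V_i(x)$. The smaller and the larger value of $f$ at the endpoints of $e$ are denoted by $f_\wedge(e)$ and $f_\vee(e)$.

Let $\pi(x)$ be the point of $\cC$ closest to $x$, with ties broken lexicographically. \emph{A function $f$ on $\cC$ is always extended to $\Z^d$ as $f\circ\pi$.} This does not affect $\Gamma f$. The phrase ``for large $n$'' means for $n$ beyond an almost surely finite random variable, which does not depend on the functions under consideration.

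We use the maximal inequalities $|\{\cM f>a\}|\le c\sum_x|f(x)|/a$ and $\PP[\cM F>a]\le c\,\EE|F|/a$. We also use the spatial ergodic theorem (see \cite[Chapter 6]{Kr85}): for $F\in L^1(\PP)$, almost surely,
\begin{equation}\label{eq:erg}
n^{-d}\sum_zF(z)\eta(z/n)\longrightarrow\EE[F]\int_{\R^d}\eta ,
\end{equation}
uniformly over indicators $\eta$ of boxes in a bounded set, and hence also over bounded equicontinuous families of functions supported in a bounded set.

Next we recall the usual construction of the flows, cf.\ \cite{Bi11}. Consider the Hilbert space of random vectors with squared norm $\sum_i\EE[\om_iV_i^2]$. Let $a^\xi$ be the projection of the constant vector $\xi$ onto the orthogonal complement of $\{\nabla\phi:\phi\in L^\infty(\PP)\}$. Its squared norm is $\xi\cdot A\xi$, so $\EE[\om_ia_i^\xi]=(A\xi)_i$ by polarization. Orthogonality to gradients says that $(\om_ia^\xi_i)_i$ is divergence-free. Put $b^\xi:=a^{A^{-1}\xi}$ and $j_i^\xi:=\om_ib_i^\xi$. Then $j^\xi$ is integrable and linear in $\xi$, and
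\begin{equation}\label{eq:flow}
\sum_i\big(j^\xi_i(x)-j^\xi_i(x-e_i)\big)=0,\qquad\EE[j^\xi]=\xi,\qquad\sum_i\EE\big[\om_i(b_i^\xi)^2\big]=\xi\cdot A^{-1}\xi=\frac{4\sigma(\xi)}{\bar\theta}.
\end{equation}

\begin{lemma}\label{lem:avg}
Let $F\in L^1(\PP)$ and $\eps>0$. For every sufficiently large $L\in\N$ there is $c=c(F,\eps,L)$ such that, for large $n$ and all $u:\cC\to[0,1]$, each of
\[
\av{|F|\osc_1u}_n,\qquad\av{|S_L(Fu)-\EE[F]u|}_n,\qquad\big|\av{(F-\EE[F])u\eta}_n\big|
\]
is at most $\eps+c\av{\Gamma u}_{2n}$. Here $\eta$ is any function supported in $B(0,n)$ with $|\eta|\le1$ and $|\nabla\eta|\le1/n$.
\end{lemma}

\begin{proof}
Fix $L\in\N$. Let $G_K$ be the event that $|F|\le K$ and that any two points of $\pi(B(0,L))$ are joined within $B(0,K)$ by a path with conductances at least $1/K$. By Assumption \ref{ass:erg}, $\PP[G_K]\to1$ as $K\to\infty$. For $x\in G_K$ the Cauchy--Schwarz inequality gives
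\begin{equation}\label{eq:local}
(\osc_Lu(x))^2\le K(2K+1)^{2d}\av{\Gamma u}_{x,K}.
\end{equation}
Hence $|F|\osc_Lu\le|F|\one_{G_K^c}+\eps/2+c(K,\eps)S_K\Gamma u$. Choosing $K$ with $\EE[|F|\one_{G_K^c}]<\eps/2$, we obtain for large $n$
\begin{equation}\label{eq:oscL}
\av{|F|\osc_Lu}_n\le\eps+c\av{\Gamma u}_{2n}.
\end{equation}
This proves the first bound. For the second, note that
\[
|S_L(Fu)-\EE[F]u|\le(S_L|F|)\osc_Lu+|S_LF-\EE[F]|.
\]
We apply \eqref{eq:oscL} to $S_L|F|$ and use that $\EE|S_LF-\EE[F]|\to0$ as $L\to\infty$. The third bound follows from the second, because $\sum Fu\eta=\sum S_L(Fu)\eta+\sum Fu(\eta-S_L\eta)$ and $|\eta-S_L\eta|\le(dL/n)\one_{B(0,n+L)}$.
\end{proof}

The next lemma is the form of the constancy lemma that we need. As in \cite{Al86,DR16}, the point is a weak $L^1$ estimate for singular integrals.

\begin{lemma}\label{lem:allard}
Let $f,g_l,Y_{li}$, $1\le l,i\le d$, be bounded measurable functions on $(-2,2)^d$ with $\partial_lf=g_l+\sum_i\partial_iY_{li}$ in the sense of distributions. Let $\Lambda:=\|g\|_{L^1}+\|Y\|_{L^1}$. Then there is $m\in\R$ such that
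\[
\mathrm{Leb}\{z\in(-1,1)^d:|f(z)-m|>a\}\le c(d)\Lambda/a\qquad\text{for all }a>0.
\]
\end{lemma}

\begin{proof}
Extend $g$ and $Y$ by zero. With $U$ the fundamental solution of the Laplacian, let $f_1:=\sum_l\partial_lU*g_l$ and $f_2:=\sum_{l,i}\partial_l\partial_i(U*Y_{li})$. Since $\nabla U$ is locally integrable, $f_1$ has $L^1$ norm at most $c\Lambda$ on $(-1,1)^d$. The Calder\'on--Zygmund inequality \cite[Chapter II]{St70a} gives $\mathrm{Leb}\{|f_2|>a\}\le c\Lambda/a$. The function $h:=f-f_1-f_2$ is harmonic in $(-2,2)^d$. Let $\psi$ be a smooth radial probability density supported in the ball of radius $1/2$. On $(-1,1)^d$,
\[
\partial_lh=\partial_lh*\psi=g_l*\psi+\sum_iY_{li}*\partial_i\psi-\partial_l(f_1+f_2)*\psi.
\]
All derivatives of $U*\psi$ of positive order are bounded, so $|\partial_lh|\le c\Lambda$ there. Take $m:=h(0)$.
\end{proof}

Let $m_f(x,n)$ be the median of the values of $f$ on $B(x,n)$. It is unique, as $|B(x,n)|$ is odd.

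\begin{proposition}\label{prop:poincare}
There is $c_3$ such that for every $\eps>0$ there is a finite random variable $R_\eps$ with the following property. For all $x\in\Z^d$, integers $n\ge R_\eps(x)$, $f:\cC\to\R$ and $a>0$,
\[
\frac{|\{z\in B(x,n):|f(z)-m_f(x,n)|\ge a\}|}{|B(x,n)|}\le\eps+\frac{c_3n}a\av{\Gamma f}_{x,8n}^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $x=0$ and $u:=1\wedge\big((f-m_f(0,n))_+/a\big)$, so that $\Gamma u\le a^{-2}\Gamma f$. We may assume $n^2\av{\Gamma u}_{8n}\le1$. By \eqref{eq:flow},
\[
\sum_i\big((j_i^{e_l}u)(z)-(j_i^{e_l}u)(z-e_i)\big)=\sum_i(j_i^{e_l}\nabla_iu)(z-e_i)=:g_l(z).
\]
Identify a function $v$ on $\Z^d$ with the step function equal to $v(z)$ on $z+[-\frac12,\frac12)^d$. Let $\Pi_iv:=\int_0^1v(\cdot-se_i)\,ds$, so that $\partial_i\Pi_iv=v-v(\cdot-e_i)$. Applying $S_L$ to the last display yields
\[
\partial_lu=S_Lg_l+\sum_i\partial_iY_{li},\qquad Y_{li}:=\delta_{li}u-\Pi_iS_L(j_i^{e_l}u).
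\]
We have $|Y_{li}|\le\osc_1u+\Pi_i|S_L(j_i^{e_l}u)-\delta_{li}u|$ and $\EE[j_i^{e_l}]=\delta_{li}$. Given $\delta>0$, Lemma \ref{lem:avg} thus provides $L$ such that, for large $n$, the mean of $|Y|$ over $(-2n-1,2n+1)^d$ is at most $\delta$. For large $n$, the mean of $|S_Lg_l|$ over this cube is at most
\[
c\,\Big\langle\sum_i\om_i(b_i^{e_l})^2\Big\rangle_{8n}^{1/2}\av{\Gamma u}_{8n}^{1/2}\le c\av{\Gamma u}_{8n}^{1/2},
\]
with $c$ independent of $\delta$ and $L$. Rescale by $n+\frac12$ and apply Lemma \ref{lem:allard} at level $1/3$. It follows that one of the sets $\{u=0\}$ and $\{u=1\}$ occupies a proportion at most $c\delta+cn\av{\Gamma u}_{8n}^{1/2}$ of $B(0,n)$. The first occupies at least one half, so the bound holds for the second. The same argument applies to $-f$.
\end{proof}

Fix $R:=R_\eps$ with $\eps=2^{-d-2}$. We call the numbers $1,2,4,\dots$ dyadic.

\begin{corollary}\label{cor:median}
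There is a finite random variable $H$ such that the following hold for all $f:\cC\to\R$, $x\in\cC$, dyadic $n$ and $y\in B(x,n)$:
\begin{align}
|m_f(y,n)-m_f(x,2n)|&\le c\,n\av{\Gamma f}_{x,16n}^{1/2}\qquad\text{if }n\ge R(x),\label{eq:median}\\
|f(x)-m_f(y,n)|&\le n\,H(x)\big(\cM\Gamma f(x)\big)^{1/2}.\label{eq:haj}
\end{align}
\end{corollary}

\begin{proof}
Let $a$ be the left side of \eqref{eq:median}. Then $|f-m_f(x,2n)|\ge a$ on at least half of $B(y,n)$, hence on a proportion at least $2^{-d-1}$ of $B(x,2n)$. Proposition \ref{prop:poincare} gives \eqref{eq:median}. Let $n_0$ be the least dyadic number with $n_0\ge R(x)$. As in \eqref{eq:local}, $\osc_{2n_0}f(x)\le H_0(x)(\cM\Gamma f(x))^{1/2}$ for a finite random variable $H_0$. This proves \eqref{eq:haj} for $n\le n_0$. For larger $n$, add up \eqref{eq:median} over the dyadic scales between $n_0$ and $n$.
\end{proof}

\section{Near-diagonal lower bounds}\label{sec:near}

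Let $d\QQ:=(\theta/\bar\theta)\,d\PP$. Since $\bar\mu$ and $\bar\theta$ are finite and $\cC$ is connected, $X$ does not explode, and the process $(\tau_{X_t}\om)$ is reversible and ergodic under $\QQ$; see \cite{DFGW89,Bi11}. For every event $G$ we have
\begin{equation}\label{eq:stein}
\lim_{t\to\infty}\Pw_0[X_t\in G]=\QQ[G]\qquad\QQ\text{-a.s.}
\end{equation}
We recall Stein's argument \cite{St70b}. Let $\varphi(t):=\Pw_0[X_t\in G]$. By the spectral theorem, $\int_0^\infty s\varphi'(s)^2ds$ has finite $\QQ$-expectation. Hence $\varphi(t)-\frac1t\int_0^t\varphi=\frac1t\int_0^ts\varphi'(s)\,ds\to0$ almost surely, and \eqref{eq:stein} follows from Birkhoff's theorem.

Let $(P_t)$ be the semigroup of $X$. It is self-adjoint on $\ell^2(\cC,\theta)$ with Dirichlet form $\cE$. In this section, $\|\cdot\|_1$, $\|\cdot\|_2$ and $(\cdot,\cdot)$ refer to the measure $\theta$, and $p_t:=p^\om(t,0,\cdot)$.

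\begin{lemma}\label{lem:clt}
For $\QQ$-a.e.\ $\om$, the law of $X_t/\sqrt t$ under $\Pw_0$ converges to $\mathcal N(0,\Sigma)$.
\end{lemma}

\begin{proof}
The field $a^\xi-\xi$ is a limit of gradients. So there is $\chi:\cC\to\R^d$ with $\chi(0)=0$ and $\nabla(\xi\cdot\chi)=a^\xi-\xi$ on edges of positive conductance. Then $M_t:=X_t+\chi(X_t)$ is a martingale. Under the annealed law it has stationary ergodic increments with covariance $\Sigma$ per unit time. The ergodic theorem and the martingale central limit theorem show in the usual way that $M_t/\sqrt t\Rightarrow\mathcal N(0,\Sigma)$ under $\Pw_0$, $\QQ$-a.s.; see \cite{DFGW89,Bi11}.

The mean of the stationary field $\Gamma(\chi-\phi)$, summed over coordinates, can be made arbitrarily small with bounded $\phi:\Omega\to\R^d$. By the maximal inequality, there are bounded $\phi_l$ such that
\[
G_l:=\{0\in\cC,\ H\,(\cM\Gamma(\chi-\phi_l))^{1/2}\le2^{-l}\}\quad\text{satisfies}\quad\QQ[G_l]\ge1-2^{-l}.
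\]
Thus $\QQ$-a.s.\ $0\in G_l$ for all large $l$. If $0$ and $X_t$ lie in $G_l$, then \eqref{eq:haj}, applied at both points with the same cube, gives
\[
|X_t-M_t|\le2\|\phi_l\|_\infty+2^{2-l}|X_t|.
\]
By \eqref{eq:stein} and the tightness of $M_t/\sqrt t$, we conclude that $(X_t-M_t)/\sqrt t\to0$ in $\Pw_0$-probability.
\end{proof}

The next lemma shows that the walk does not concentrate on small sets. The maximal function is used as in Hedberg's proof of the Sobolev inequality \cite{He72}.

\begin{lemma}\label{lem:ui}
Let $\bar p_t:=t^{-1}\int_0^\infty e^{-s/t}p_s\,ds$. Then, $\QQ$-a.s.,
\[
\lim_{\Lambda\to\infty}\limsup_{t\to\infty}\big\|\bar p_t\one_{\{\bar p_t>\Lambda t^{-d/2}\}}\big\|_1=0.
\]
\end{lemma}

\begin{proof}
Fix $K\in\N$ and call $z\in\Z^d$ regular if $|\pi(z)-z|\le K$ and $\theta(\pi(z))\ge1/K$. Let $G$ be the event that $H\le K$, that $1/K\le\theta\le K$, and that for all $n\ge K$ at least three quarters of the points of $B(0,n)$ are regular. Then $\QQ[G]\to1$ as $K\to\infty$.

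Let $0<a\le K$ and $f:=\bar p_t\wedge a$. The resolvent equation $\cE(\bar p_t,f)+t^{-1}(\bar p_t,f)=t^{-1}f(0)$ gives $\cE(f)\le\cE(\bar p_t,f)\le a/t$. Since $\|\bar p_t\|_1=1$, at most $2K(2K+1)^d/a$ regular points satisfy $f\ge a/2$. Hence there is a dyadic $n\le c(K)a^{-1/d}$ such that $m_f(y,n)\le a/2$ for all $y\in G$. If $y\in G$ and $\bar p_t(y)\ge a$, then \eqref{eq:haj} gives $\cM\Gamma f(y)\ge(a/2Kn)^2$. By the maximal inequality,
\[
|\{y\in G:\bar p_t(y)\ge a\}|\le c(K)\,n^2a^{-2}\cE(f)\le c(K)\,a^{-1-2/d}\,t^{-1}.
\]
For $a>K$ this set is empty, because $\bar p_t\theta\le1$. Summing over $a=2^l\Lambda t^{-d/2}$, $l\ge0$, we find that $G$ contributes at most $c(K)\Lambda^{-2/d}$ to the norm in the statement. By \eqref{eq:stein}, $\|\bar p_t\one_{G^c}\|_1\to\QQ[G^c]$. Now let $\Lambda\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proposition}\label{prop:llt}
$\QQ$-a.s., $\Delta_t:=\|p_t-k_t\|_1\to0$ as $t\to\infty$.
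\end{proposition}

\begin{proof}
\emph{Step 1.} We approximate $p_t$ by a function of controlled energy. Fix $\Lambda$, let $J:=\{\bar p_t\le\Lambda t^{-d/2}\}$ and
\[
v:=\frac2t\int_0^{t/2}P_{t-s}(p_s\one_J)\,ds.
\]
Since $\frac2t\int_0^{t/2}p_s\,ds\le4\bar p_t$, we have
\begin{equation}\label{eq:pv}
\|p_t-v\|_1\le4\|\bar p_t\one_{J^c}\|_1.
\end{equation}
For $\alpha\in\{0,\frac12\}$ and $f\in\ell^2(\cC,\theta)$ let $f^*:=\sup_{t/2\le s\le t}|(-\cL)^\alpha P_sf|$. By the spectral theorem,
\[
\|f^*\|_2\le\|(-\cL)^\alpha P_tf\|_2+\int_{t/2}^t\|(-\cL)^{1+\alpha}P_sf\|_2\,ds\le ct^{-\alpha}\|f\|_2.
\]
Moreover $|((-\cL)^\alpha v,f)|\le4(\bar p_t\one_J,f^*)$ and $\|\bar p_t\one_J\|_2^2\le\Lambda t^{-d/2}$. By duality,
\begin{equation}\label{eq:ven}
\|v\|_2^2+t\,\cE(v)\le c\Lambda t^{-d/2}.
\end{equation}

\emph{Step 2.} Fix $\rho\ge1$ and $\delta\in(0,1)$, and let $n:=\lfloor\delta^2\sqrt t\rfloor$. In this step $c$ may depend on $\Lambda$ and $\rho$. Tile $\Z^d$ with translates of $B(0,n)$. Let $B_l$ be the tiles that meet $B(0,\rho\sqrt t)$, and let $U$ be their union. By \eqref{eq:erg}, for large $t$ each $B_l$ contains a point $x_l$ with $R_\delta(x_l)\le n$. Let $m_l:=m_v(x_l,2n)$ and
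\[
Z:=\bigcup_l\{y\in B_l:|v(y)-m_l|\ge\delta t^{-d/2}\}.
\]
Proposition \ref{prop:poincare}, the Cauchy--Schwarz inequality and \eqref{eq:ven} give
\[
|Z|\le c\delta|U|+c\,n\,\delta^{-1}t^{d/2}|U|^{1/2}\cE(v)^{1/2}\le c\delta t^{d/2}.
\]
Since $\theta(Z)\le K|Z|+\sum_U\theta\one_{\{\theta>K\}}$ for every $K$, it follows that $\limsup_tt^{-d/2}\theta(Z)\to0$ as $\delta\to0$. Let $\psi:=m_l-k_t(x_l)$ on $B_l\setminus Z$ and $\psi:=0$ on $Z$. For large $t$,
\begin{equation}\label{eq:vpsi}
\|(v-k_t-\psi)\one_U\|_1\le c\delta+\|v\|_2\,\theta(Z)^{1/2}+k_t(0)\theta(Z).
\end{equation}
As $\psi$ does not change sign within a tile,
\[
\|(p_t-k_t)\one_U\|_1\le\sum_l|(p_t-k_t,\one_{B_l})|+2\|(p_t-k_t-\psi)\one_U\|_1.
\]
The number of tiles stays bounded as $t\to\infty$, so the sum tends to zero by Lemma \ref{lem:clt} and \eqref{eq:erg}. Let $t\to\infty$, $\delta\to0$ and $\Lambda\to\infty$, in this order. By \eqref{eq:pv}--\eqref{eq:vpsi} and Lemma \ref{lem:ui}, we get $\|(p_t-k_t)\one_{B(0,\rho\sqrt t)}\|_1\to0$. Finally, the masses of $p_t\theta$ and $k_t\theta$ outside $B(0,\rho\sqrt t)$ are small for large $\rho$ and $t$, by Lemma \ref{lem:clt} and because $\cM\theta(0)<\infty$.
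\end{proof}

\begin{corollary}\label{cor:near}
For $\eps\in(0,1)$ and $\rho\ge1$ there is a finite random variable $N_{\eps,\rho}$ such that $p^\om(t,x,y)\ge(1-\eps)k_t(x-y)$ whenever $x,y\in\cC$, $|x-y|\le\rho\sqrt t$ and $t\ge N_{\eps,\rho}(x)\vee N_{\eps,\rho}(y)$.
\end{corollary}

\begin{proof}
Non-negative numbers satisfy $ab\ge a'b'-b'|a-a'|-a'|b-b'|$. So the semigroup property gives
\[
p^\om(2t,x,y)\ge\sum_zk_t(z-x)k_t(z-y)\theta(z)-k_t(0)\big(\Delta_t(x)+\Delta_t(y)\big).
\]
By \eqref{eq:erg} for $\tau_x\om$, the sum is at least $k_{2t}(x-y)-o(t^{-d/2})$, uniformly in $|y-x|\le\rho\sqrt{2t}$. In this range $k_{2t}(x-y)\ge c(\rho)t^{-d/2}$, and Proposition \ref{prop:llt} concludes the proof.
\end{proof}

\section{Off-diagonal lower bounds}\label{sec:off}

Let $T_V:=\inf\{s\ge0:X_s\in V\}$ for a non-empty $V\subset\cC$. For $\lambda>0$, the function $u(z):=\Ew_z[e^{-\lambda T_V}]$ is positive and equals $1$ on $V$. It satisfies $\cL u\le\lambda u$ on all of $\cC$, and
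\begin{equation}\label{eq:laplace}
\Pw_z[T_V\le s]\ge u(z)-e^{-\lambda s},\qquad s>0.
\end{equation}

\begin{lemma}\label{lem:log}
Let $u:\cC\to(0,\infty)$ satisfy $\cL u\le\lambda u$, and let $w:=-\log u$. If $n\ge\lambda^{-1/2}$ is an integer and $\av{\mu+\theta}_{x,3n}\le K$, then
\[
\av{\Gamma w}_{x,n}^{1/2}\le c(d,K)\log(1+\sqrt\lambda).
\]
\end{lemma}

\begin{proof}
Let $\eta(z):=1\wedge(3-|z-x|/n)_+$. Multiplying $\cL u\le\lambda u$ by $\eta^2\theta/u$ and summing gives
\[
\sum_{\{y,z\}:\,\om(y,z)>0}\om(y,z)\bigg(\eta(y)\sqrt{\frac{u(z)}{u(y)}}-\eta(z)\sqrt{\frac{u(y)}{u(z)}}\bigg)^2\le\lambda\sum\eta^2\theta+\cE(\eta)\le cK\lambda n^d.
\]
On edges meeting $B(x,n)$ the square equals $\Psi((\nabla w)^2)$, where $\Psi(s):=2\cosh\sqrt s-2$. This function is convex and vanishes at $0$, and $\av\mu_{x,n}\le3^dK$. Jensen's inequality therefore gives $\Psi(\av{\Gamma w}_{x,n}/(3^dK))\le c\lambda$. The claim follows from $\Psi(s)\ge(e^{\sqrt s/2}-1)^2$.
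\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $N_1:=N_{1/2,4}$ be as in Corollary \ref{cor:near}, and $G:=\{N_1\le K,\ \theta\ge1/K\}$. Now call $z$ regular if $|\pi(z)-z|\le K$ and $\pi(z)\in G$. Fix $K\in\N$ such that the origin is regular with probability greater than $3/4$. Choose $N\ge3N_1$ such that $\sqrt N/2\ge K\vee R$ and such that, for all $n\ge\sqrt N/2$, we have $\av{\mu+\theta}_n\le2(\bar\mu+\bar\theta)$ and at least three quarters of the points of $B(0,n)$ are regular.

Let $t\ge N(x)\vee N(y)$ and $D:=|x-y|$. By Corollary \ref{cor:near} we may assume $D>\sqrt t$, and we have
\begin{equation}\label{eq:nd}
p^\om(s,x,z)\ge ct^{-d/2}\qquad\text{for }s\in[t/3,t],\ z\in V:=G\cap B(x,2\sqrt t).
\end{equation}
The same holds with $y$ in place of $x$. Put $\Xi:=D\log(1+D/t)\ge\log2$ and $\lambda:=L^2\Xi/t$, where $L\ge3$ is chosen below. Then $t^{-1/2}\le\sqrt\lambda\le LD/t$. Let $w(z):=-\log\Ew_z[e^{-\lambda T_V}]$.

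Take dyadic numbers $n_0\in(\sqrt t/2,\sqrt t]$ and $n_1\in[D,2D)$. The function $w$ vanishes at the regular points of $B(x,n_0)$, so $m_w(x,n_0)=0$. Consider the chain of cubes
\[
B(x,n_0),\ B(x,2n_0),\dots,B(x,2n_1),\ B(y,n_1),\ B(y,n_1/2),\dots,B(y,n_0).
\]
By \eqref{eq:median} and Lemma \ref{lem:log}, the medians of $w$ on two consecutive cubes, of radii $n$ and $2n$, differ by at most $cn\log(1+\sqrt\lambda)$. Hence
\[
m_w(y,n_0)\le c_4D\log(1+LD/t)\le c_4L\,\Xi,
\]
with $c_4$ independent of $L$. At least a quarter of the points of $B(y,n_0)$ are regular and satisfy $w\le c_4L\Xi$. Their images under $\pi$ form a set $W\subset G\cap B(y,2\sqrt t)$ with $\theta(W)\ge ct^{d/2}$. Choose $L:=3(c_4+1)$. Then \eqref{eq:laplace} gives
\[
\Pw_z[T_V\le t/3]\ge e^{-c_4L\Xi}-e^{-L^2\Xi/3}\ge\tfrac12e^{-c_4L\Xi},\qquad z\in W.
\]
By the strong Markov property and \eqref{eq:nd}, $p^\om(2t/3,z,x)\ge ct^{-d/2}e^{-c_4L\Xi}$ for $z\in W$. Therefore
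\[
p^\om(t,y,x)\ge\sum_{z\in W}p^\om(t/3,y,z)\,p^\om(2t/3,z,x)\,\theta(z)\ge ct^{-d/2}e^{-c_4L\Xi}.\qedhere
\]
\end{proof}

The optimal constant comes from the following estimate between sets.

\begin{proposition}\label{prop:transport}
For every $\eps\in(0,1)$ there are $\beta,\gamma_0,c_\eps>0$ with the following property. For every event $G\subset\{0\in\cC\}$ with $\EE[\theta\one_{G^c}]\le\beta$ there is a finite random variable $N_2$ such that, if $D:=|x-y|\ge N_2(x)$ and $0<t\le\gamma_0D^2$, then
\[
\sum_{z\in G\cap B(x,\eps D)}\ \sum_{z'\in G\cap B(y,\eps D)}p^\om(t,z,z')\theta(z)\theta(z')\ge c_\eps D^d\exp\Big(-\frac{\sigma(x-y)+\eps D^2}t\Big).
\]
\end{proposition}

\begin{proof}
Let $x=0$, $\xi:=y/D$ and $\gamma:=t/D^2$. We may assume $\gamma\le1/2$ and $\beta<\bar\theta$, so that $V:=G\cap B(0,\eps D)$ is non-empty for large $D$. For $s\in[0,1]$ and $z\in\cC$ put
\[
u_s(z):=\Pw_z[X_{st}\in V],\qquad v_s:=u_s^\gamma,\qquad h_s:=u_s^{\gamma/2}.
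\]
These functions take values in $[0,1]$ and are continuous in $s$. For $s>0$ they are positive and continuously differentiable. We often drop the index $s$. In this proof $c$ may depend on $\eps$, and all thresholds for $D$ are uniform in $\xi$, $s$ and $t$.

\emph{Step 1.} We first bound the energy of $h$. By concavity,
\[
\Upsilon(z,z'):=\gamma u(z)^{\gamma-1}\big(u(z')-u(z)\big)-\big(v(z')-v(z)\big)\ge0.
\]
The Cauchy--Schwarz inequality for $\int_{u(z)}^{u(z')}a^{\gamma/2-1}da$ gives
\begin{align*}
\Upsilon(z,z')+\Upsilon(z',z)&=\gamma\big(u(z')-u(z)\big)\big(u(z)^{\gamma-1}-u(z')^{\gamma-1}\big)\\
&\ge4(1-\gamma)\gamma^{-1}\big(h(z')-h(z)\big)^2.
\end{align*}
The heat equation reads $\theta(z)\partial_sv(z)=t\sum_{z'}\om(z,z')\big(v(z')-v(z)+\Upsilon(z,z')\big)$. Hence, for finitely supported $\eta\ge0$,
\begin{equation}\label{eq:hj}
\sum_z\theta\eta\,\partial_sv\ge4(1-\gamma)D^2\sum_e\om\,\eta_\wedge(\nabla h)^2-\gamma D^2\sum_e\om\,\nabla\eta\,\nabla v.
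\end{equation}
Take $\eta=\zeta^2$ with $\zeta(z):=1\wedge(8-|z|/D)_+$. Since $|\nabla v|\le2|\nabla h|\le2$, we have $|\nabla\eta\nabla v|\le2\zeta_\wedge^2(\nabla h)^2+4(\nabla\zeta)^2$. Integrating \eqref{eq:hj} over $s$, and using $4-6\gamma\ge1$ and $0\le v\le1$, we obtain for large $D$
\begin{equation}\label{eq:hen}
\int_0^1\cD(s)\,ds\le c\av{\mu+\theta}_{8D}\le c,\qquad\text{where }\cD(s):=D^2\av{\Gamma h_s}_{6D}.
\end{equation}

\emph{Step 2.} Fix a smooth probability density $\psi$ with support in $(-\eps,\eps)^d$, and let
\[
\eta_s(z):=\psi(z/D-s\xi),\qquad I(s):=D^{-d}\sum_z\theta\,\eta_sv_s.
\]
Let $\delta\in(0,1)$. We write $a\approx b$ if $|a-b|\le c(\delta+\gamma)(1+\cD(s))$ for large $D$. Here the threshold for $D$ may depend on $\delta$, but $c$ may not. We apply Lemma \ref{lem:avg}, with $n=3D$ and accuracy $\delta$, to the function $v$ and the finitely many fields $\theta$, $j_i^{e_l}$ and $\om_ib_i^{e_l}b_i^{e_m}$. The resulting errors are at most $\delta+c(\delta)D^{-2}\cD(s)\approx0$.

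We have $\partial_s\eta_s(z)=-\sum_i\xi_i(\partial_i\psi)(z/D-s\xi)$, and $(\partial_i\psi)(z/D-s\xi)$ differs from $D\nabla_i\eta_s(z)$ by at most $c/D$. Lemma \ref{lem:avg} allows us to replace first $\theta$ by $\bar\theta$ and then $\xi$ by $j^\xi$. As $j^\xi$ is divergence-free,
\begin{align}
D^{-d}\sum_z\theta v\,\partial_s\eta&\approx-\bar\theta D^{1-d}\sum_{z,i}j_i^\xi(z)\,v(z)\nabla_i\eta(z)\notag\\
&=\bar\theta D^{1-d}\sum_{z,i}j_i^\xi(z)\,\eta(z+e_i)\nabla_iv(z)\approx\bar\theta D^{1-d}\sum_e\eta_\wedge\,j^\xi\nabla v.\label{eq:drift}
\end{align}
The error in the last step is at most $c\sqrt{\cD(s)}/D$, by $|\nabla\eta|\le c/D$ and the Cauchy--Schwarz inequality. In the same way,
\begin{equation}\label{eq:visc}
\gamma D^{2-d}\Big|\sum_e\om\nabla\eta\nabla v\Big|\le c\gamma\sqrt{\cD(s)}\approx0.
\end{equation}
Since $|\nabla_iv|\le2(v+\osc_1v)^{1/2}|\nabla_ih|$, Young's inequality gives
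\[
\bar\theta D\,|j_i^\xi\nabla_iv|\le4(1-\gamma)D^2\om_i(\nabla_ih)^2+\frac{\bar\theta^2}{4(1-\gamma)}\om_i(b_i^\xi)^2(v+\osc_1v).
\]
When this is inserted into \eqref{eq:drift}, the first term is cancelled by the positive term in \eqref{eq:hj}. For the second we use $\eta_\wedge\le\eta(z)$. By Lemma \ref{lem:avg} and \eqref{eq:flow},
\[
\frac{\bar\theta^2D^{-d}}{4(1-\gamma)}\sum_{z,i}\eta\,\om_i(b_i^\xi)^2(v+\osc_1v)\approx\sigma(\xi)\,\bar\theta D^{-d}\sum_z\eta v\approx\sigma(\xi)I(s).
\]
Together with \eqref{eq:visc}, this shows that
\[
I'(s)\ge-\sigma(\xi)I(s)-c(\delta+\gamma)(1+\cD(s)),\qquad 0<s\le1.
\]
By \eqref{eq:hen}, $I(1)\ge e^{-\sigma(\xi)}I(0)-c(\delta+\gamma)$.

\emph{Step 3.} Let $W:=\{z\in G\cap B(y,\eps D):v_1(z)\ge e^{-\sigma(\xi)-\eps}\}$. Since $v_0=\one_V$ on $\cC$, \eqref{eq:erg} gives for large $D$
\[
I(0)\ge\bar\theta-\beta-\delta,\qquad I(1)\le\bar\theta e^{-\sigma(\xi)-\eps}+\beta+\delta+\|\psi\|_\infty D^{-d}\theta(W).
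\]
Hence $\|\psi\|_\infty D^{-d}\theta(W)\ge\bar\theta e^{-\sigma(\xi)}(1-e^{-\eps})-c(\beta+\delta+\gamma)$. As $|\xi|=1$, we can choose $\beta,\delta,\gamma_0$ depending on $\eps$ such that $\theta(W)\ge c_\eps D^d$. On $W$ we have $u_1=v_1^{1/\gamma}\ge\exp(-(\sigma(y)+\eps D^2)/t)$, and the double sum in the statement is at least $\sum_Wu_1\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\eps<1/4$, let $\beta,\gamma_0,c_\eps$ be as in Proposition \ref{prop:transport}, and let $N$ be as in part (ii). Choose $K$ such that $G:=\{0\in\cC,\ N\le K\}$ satisfies $\EE[\theta\one_{G^c}]\le\beta$. Choose $\rho\ge1\vee\gamma_0^{-1/2}$ with $c_1^2c_\eps\rho^d\ge k_1(0)$. Let
\[
N_\eps:=N_{\eps,\rho}\vee N_2^2\vee\eps^{-1}(K\vee N),
\]
and suppose $t\ge N_\eps(x)\vee N_\eps(y)$. If $D:=|x-y|\le\rho\sqrt t$, apply Corollary \ref{cor:near}. Otherwise, split $t$ into the three parts $\eps t$, $(1-2\eps)t$ and $\eps t$. By \eqref{eq:crude},
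\[
p^\om(\eps t,x,z)\ge c_1t^{-d/2}e^{-c_2\eps D^2/t},\qquad z\in G\cap B(x,\eps D),
\]
and likewise at $y$. Using Proposition \ref{prop:transport} for the middle part, we get
\[
p^\om(t,x,y)\ge c_1^2c_\eps\frac{D^d}{t^d}\exp\Big(-\frac{2c_2\eps D^2}t-\frac{\sigma(x-y)+\eps D^2}{(1-2\eps)t}\Big)\ge k_t(0)e^{-(1+c\eps)\sigma(x-y)/t}.
\]
Here $c$ does not depend on $\eps$, so the claim follows by renaming $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
By Theorem \ref{thm:main}, (a) implies (b), which clearly implies (c). Assume (c). On $\{0\in\cC\}$, for every $K$ and large $t$,
\begin{equation}\label{eq:minor}
\Pw_0[X_t=y]\ge ct^{-d/2}\theta(y)\one_{\{N(y)\le K\}},\qquad|y|\le\sqrt t.
\end{equation}
Summing over $y$, the ergodic theorem gives $c\,\EE[\theta\one_{\{N\le K\}}]\le1$ for all $K$. Thus $\bar\theta<\infty$, which for the CSRW also means $\bar\mu<\infty$. From \eqref{eq:minor}, \eqref{eq:erg} and Fatou's lemma we further obtain
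\begin{equation}\label{eq:varlow}
\liminf_{t\to\infty}t^{-1}\,\EE_\QQ\Ew_0[(\xi\cdot X_t)^2]\ge c|\xi|^2.
\end{equation}

For an upper bound we use time reversal, cf.\ \cite{DFGW89}. Let $f(x):=\xi\cdot x+\phi(x)$ with $\phi\in L^\infty(\PP)$. Then $\cL f$ and $\Gamma f$ are stationary fields. The martingale
\[
M_t:=f(X_t)-f(0)-\int_0^t\cL f(X_s)\,ds
\]
has second moment $t\,\EE[\Gamma f]/\bar\theta$ under $\QQ\otimes\Pw_0$. By reversibility, this law is preserved by the map $(\om,(X_s)_{s\le t})\mapsto(\tau_{X_t}\om,(X_{t-s}-X_t)_{s\le t})$, with paths taken right-continuous. The map changes the sign of $f(X_t)-f(0)$ and leaves the integral unchanged. Hence $f(X_t)-f(0)=\frac12(M_t-\hat M_t)$, where $\hat M_t$ has the law of $M_t$. As $\phi$ is bounded, the left side of \eqref{eq:varlow} is at most $\EE[\Gamma f]/\bar\theta$. Taking the infimum over $\phi$ gives $2\,\xi\cdot A\xi/\bar\theta\ge c|\xi|^2$.
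\end{proof}

\section{Lower bounds under moment conditions}\label{sec:one}

In this section the hypotheses of Theorem \ref{thm:one} hold. They imply Assumption \ref{ass:A}, by the inequality in Example \ref{ex}(i). We may assume $p,q,r<\infty$. Note that $q,r>1$, and that $p>1$ if $d\ge3$. Let $\nu(x):=\sum_{e\ni x}\om(e)^{-1}$. The next lemma shows that the walk reaches a set of high density quickly enough from \emph{every} starting point.

\begin{lemma}\label{lem:dg}
For $K\ge1$ and $\eps\in(0,1)$ there are $\beta\in(0,1)$ and $n_0$ such that the following holds. Let $n\ge n_0$ be an integer, $\av{\mu^p+\nu^q+\theta^r}_{y,6n}\le K$ and $\lambda\ge n^{-2}$. If $u:\Z^d\to(0,1]$ satisfies $\cL u\le\lambda u$ and $|\{u<1\}\cap B(y,6n)|\le\beta n^d$, then $u(y)\ge\exp(-2\eps n\sqrt\lambda)$.
\end{lemma}

\begin{proof}
Let $w:=-\log u$ and $\kappa:=n\sqrt\lambda$. Constants may depend on $d,p,q,r,K,\eps$.

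\emph{Step 1.} We claim that for $f=(w/\kappa-a)_+$, $a\ge0$, and finitely supported $\eta\ge0$,
\begin{equation}\label{eq:cacc}
\sum_e\om\,\eta_\wedge^2(\nabla f)^2\le6\sum_e\om f_\vee^2(\nabla\eta)^2+2n^{-2}\sum_z\theta\eta^2\one_{\{f>0\}}.
\end{equation}
By homogeneity it suffices to prove this for $f=(w-a)_+$, with $\lambda$ in place of $n^{-2}$. If $f(z)>0$, then $f(z)-f(z')\le w(z)-w(z')$, and so
\[
\sum_{z'}\om(z,z')\big(e^{f(z)-f(z')}-1\big)\le\lambda\theta(z).
\]
Multiply by $\eta(z)^2(1-e^{-f(z)})$ and sum over $z$. On the left, an edge $\{z,z'\}$ with $\delta:=f(z)-f(z')\ge0$ contributes $\om(z,z')$ times
\begin{align*}
&(1-e^{-\delta})\Big[\eta(z)^2(e^\delta-1)+\big(\eta(z)^2-\eta(z')^2\big)\big(1-e^{-f(z')}\big)\Big]\\
&\qquad\ge\eta(z)^2\delta^2-\delta f(z)|\nabla\eta|\big(2\eta(z)+|\nabla\eta|\big)\ge\tfrac12\eta(z)^2\delta^2-3f(z)^2(\nabla\eta)^2.
\end{align*}
This proves the claim.

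\emph{Step 2.} We choose $\eta$ as in \cite{BS21,BS22}. Write $\|f\|_{s,m}:=(n^{-d}\sum_{B(y,m)}|f|^s)^{1/s}$, and likewise for $\nabla f$, summing over the edges within $B(y,m)$. Let $s:=2q/(q+1)\in(1,2)$. By the first condition in \eqref{eq:pqr} there is $s_0\in[1,s)$ with $\frac1{s_0}\le\frac{p-1}{2p}+\frac1{d-1}$.

Let $n\le m'<m\le2n$ be integers, $\ell:=m-m'$, and $\Lambda:=\|f\|_{s_0,m}+n\|\nabla f\|_{s_0,m}$. Consider the shells $U_l:=\{l\le|z-y|\le l+1\}$, $m'\le l<m$. For at least half of them, the sums of $\mu^p$ and of $f^{s_0}+|n\nabla f|^{s_0}$ over $U_l$ are at most $8/\ell$ times the respective sums over $B(y,m)$. Each shell is a union of $4d$ lattice cubes of dimension $d-1$ and side comparable to $n$. H\"older's inequality and the Sobolev embedding $W^{1,s_0}\subset L^{2p/(p-1)}$ on these cubes give, for such shells,
\[
n^{1-d}\sum_{U_l}\mu f^2\le c\,(n/\ell)^{1/p+2/s_0}\Lambda^2.
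\]
Let $\eta$ be the function of $|z-y|$ which decreases from $1$ to $0$ in equal steps across these shells. Then $\eta=1$ on $B(y,m')$, $\eta=0$ outside $B(y,m)$, and
\begin{equation}\label{eq:cutoff}
n^{2-d}\sum_e\om f_\vee^2(\nabla\eta)^2\le c\,(n/\ell)^4\Lambda^2.
\end{equation}

\emph{Step 3.} For $0\le l\le l_*:=\lfloor\log_2n\rfloor$ let
\[
m_l:=n+\lfloor2^{-l}n\rfloor,\qquad f_l:=\big(w/\kappa-\eps(1-2^{-l})\big)_+,\qquad Y_l:=n\|\nabla f_l\|_{s,m_l}.
\]
By H\"older's inequality and the bound on $\nu$, $Y_l^2$ is at most $cn^{2-d}$ times the sum of $\om(\nabla f_l)^2$ over the edges within $B(y,m_l)$. In particular, $Y_0\le c$ by Lemma \ref{lem:log}. Since $f_l$ vanishes on half of $B(y,m_l)$, the Sobolev--Poincar\'e inequality gives $\|f_l\|_{s^*,m_l}\le cY_l$, where $s^*:=ds/(d-s)$. Therefore, for $l<l_*$,
\[
a_l:=n^{-d}|\{f_{l+1}>0\}\cap B(y,m_l)|\le\beta\wedge(c2^lY_l)^{s^*}.
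\]
Apply \eqref{eq:cacc} and \eqref{eq:cutoff} with $f=f_{l+1}$, $m=m_l$ and $m'=m_{l+1}$. Here $\ell\ge2^{-l-2}n$, and $\Lambda\le ca_l^{1/s_0-1/s}Y_l$ by H\"older's inequality. We obtain
\[
Y_{l+1}\le c4^la_l^{1/s_0-1/s}Y_l+c\,a_l^{(r-1)/2r}.
\]
The second condition in \eqref{eq:pqr} says that $(r-1)/2r>1/s^*$. So there are $\alpha>0$ and $C\ge1\vee Y_0$, independent of $\beta$ and $n$, such that
\[
Y_{l+1}\le c4^la_l^{2\alpha}Y_l\le\beta^\alpha C^{l+1}Y_l^{1+\alpha s^*}.
\]
Choose $M\ge d+1$ with $2^{M\alpha s^*}\ge C$, and then $\beta$ with $\beta^\alpha C^{1+\alpha s^*}\le2^{-M}$. By induction, $Y_l\le C2^{-Ml}$ for $l\le l_*$. Hence $f_{l_*}(y)\le cn^{d/s^*}Y_{l_*}\le c/n\le\eps$ for $n\ge n_0$, and so $w(y)\le2\eps\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $x=0$ and $\eps<1/4$. Let $N_\eps$ be as in Theorem \ref{thm:main} and $G:=\{N_\eps\le L\}$. Given $t$ and $y$, put
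\[
D:=|y|\vee\sqrt t,\qquad n:=\lfloor\eps D\rfloor,\qquad\lambda:=\eps^{-4}D^2/t^2,\qquad V:=G\cap B(y,6n).
\]
We apply Lemma \ref{lem:dg} to $u(z):=\Ew_z[e^{-\lambda T_V}]$, with $K:=1+\EE[\mu^p+\nu^q+\theta^r]$ and with $\eps^2/2$ in place of $\eps$. Fix $L$ with $13^d\,\PP[G^c]<\beta$. Since $B(y,6n)\subset B(0,3D)$ and $D\ge\sqrt t$, \eqref{eq:erg} shows that the hypotheses of the lemma hold for large $t$, simultaneously for all $y$. By \eqref{eq:laplace} and $D^2\ge t$,
\[
\Pw_y[T_V\le\eps t]\ge e^{-\eps D^2/t}-e^{-\eps^{-3}D^2/t}\ge(1-\eps)e^{-\eps D^2/t}.
\]
For $z\in V$ we have $\sigma(z)\le\sigma(y)+c\eps D^2$. If $t\ge2(L\vee N_\eps(0))$, then \eqref{eq:sharp} gives
\[
p^\om(t',z,0)\ge(1-\eps)k_t(0)e^{-(\sigma(y)+c\eps D^2)/t},\qquad z\in V,\ t'\in[(1-\eps)t,t].
\]
The strong Markov property and $D^2\le t+c\,\sigma(y)$ now yield
\[
p^\om(t,y,0)\ge(1-\eps)^2e^{-c\eps}k_t(0)e^{-(1+c\eps)\sigma(y)/t},
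\]
with $c$ independent of $\eps$. Renaming $\eps$ completes the proof.
\end{proof}

\begin{remark}\label{rem:tail}
Consider the CSRW with $1/p+1/q<2/d$. Let $N_0\geq1$ be the scale beyond which $\av{\mu^p}_n$ and $\av{\nu^q}_n$ are at most twice their means. Under mixing assumptions, the tail of this scale is estimated as in \cite[Lemma 2.6]{AH}. Then \eqref{eq:gauss} holds for all $y$ and all $t\ge cN_0(x)^2$.

Indeed, \cite[Proposition 4.7]{ADS16} gives $p^\om(s,x,z)\ge ct^{-d/2}$ for $s\in[t/2,t]$ and $z\in V:=B(x,\sqrt t/4d)$. Let $D:=\lceil|x-y|\vee\sqrt t\rceil$, $\lambda:=(LD/t)^2$ with $L\ge8d$, and $u=e^{-w}:=\Ew_\cdot[e^{-\lambda T_V}]$. By Lemma \ref{lem:log} and the Cauchy--Schwarz inequality, $\av{|\nabla w|}_{x,n}\le c\sqrt\lambda$ for $n\ge\sqrt t/8d$. The $\ell^1$ Poincar\'e inequality on dyadic scales gives $\av w_{x,7D}\le cD\sqrt\lambda$. By Markov's inequality, Lemma \ref{lem:dg} applies to $1\wedge(e^{cD\sqrt\lambda}u)$ with $n=D$. Hence $u(y)\ge e^{-cLD^2/t}$, with $c$ independent of $L$. For large $L$, \eqref{eq:laplace} with $s=t/2$ and the strong Markov property give \eqref{eq:gauss}.
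\end{remark}

\section{Green kernel estimates}\label{sec:green}

\begin{proof}[Proof of Theorem \ref{thm:green}]
(i) Let $\delta\in(0,1)$ and $z:=x-y$. If $|z|\ge N_\delta(x)\vee N_\delta(y)$, then \eqref{eq:sharp} gives
\[
g^\om(x,y)\ge(1-\delta)\int_{|z|}^\infty k_t\big(\sqrt{1+\delta}\,z\big)\,dt.
\]
The integral over $(0,\infty)$ equals $(1+\delta)^{1-d/2}\bar g(z)$. By scaling, the integral over $(0,|z|)$ is $o(\bar g(z))$ as $|z|\to\infty$. So we may take $N'_\eps:=N_\delta\vee K$, with $\delta$ small and $K$ large.

(ii) By stationarity, $\PP[N_{\eps/2}(0)\vee N_{\eps/2}(x)\le t]\ge1-2\,\PP[N_{\eps/2}>t]$ for every $x$. This is at least $1-\eps/2$ for $t\ge t_\eps$, and the first claim follows by taking expectations in \eqref{eq:sharp}. The second follows from (i) in the same way.
\end{proof}

\end{document}
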